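\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\Om{\Omega}
\def\La{\Lambda}
\def\dl{\delta}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\cd{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}[1]{\par\medskip\noindent{\bf Proof#1:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the Global Regularity of Solutions\\ to the MHD System with a Guide Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the three-dimensional reduced MHD system with equal viscosity and resistivity has global smooth solutions for data of any size. We deduce that a strong uniform magnetic field excludes singular points of the full MHD system even when the Alfv\'en waves interact strongly. This is shown in the whole space and, for slowly varying data, up to plane no-slip walls.
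\end{abstract}

\section{Introduction}

Let $\Om$ be either $\R^3$ or a layer $\T^2\times(0,L)$, where $\T^2=(\R/2\pi\mathbb Z)^2$. We study the MHD equations with unit viscosity and resistivity,
\begin{equation}
\left.
\begin{gathered}
\cd_t v+(v\cdot\nabla)v-\Delta v+\nabla p=\rot H\times H\\
\cd_t H+\rot\rot H=\rot(v\times H)\\
\dv v=\dv H=0
\end{gathered}\ \right\}\quad\mbox{in }\Om\times(0,\infty),
\label{MHD}
\end{equation}
for the velocity $v$, the pressure $p$ and the magnetic field $H$. We write $H=Be_3+h$ with a constant $B>0$ and call $Be_3$ the guide field. In the Els\"asser variables $z^\pm=v\pm h$, with $P=p+\frac12|H|^2$, the system reads
\begin{equation}
(\cd_t\mp B\cd_3)z^\pm+(z^\mp\cdot\nabla)z^\pm-\Delta z^\pm+\nabla P=0,\qquad \dv z^\pm=0.
\label{Els}
\end{equation}
The walls of the layer are no-slip perfect conductors. They may move tangentially with a given plane divergence-free velocity $U$:
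\begin{equation}
v=(U,0),\qquad H_3=B,\qquad(\rot H)_\tau=0\qquad\mbox{on }\cd\Om.
\label{BC}
\end{equation}

Put $x=(x',x_3)$, and let primes mark operators in $x'$. If the fields $z^\pm$ are horizontal and depend on $x_3$ through $y=x_3/B$, the formal limit $B\to\infty$ is the {\it reduced MHD system}
\begin{equation}
(\cd_t\mp\cd_y)Z^\pm+(Z^\mp\cdot\nabla')Z^\pm-\Delta'Z^\pm+\nabla'P=0,\qquad\dv'Z^\pm=0,
\label{RMHD}
\end{equation}
for $Z^\pm(x',y,t)\in\R^2$. We pose it for $x'\in D$ and $y\in I$, where $D=\R^2$ or $\T^2$, and $I=\R$ or $(0,\ell)$. On $\T^2$ the fields $Z^\pm$ and $U$ have zero mean. For $I=(0,\ell)$ we add the condition
\begin{equation}
Z^++Z^-=2U\qquad\mbox{at}\quad y=0,\ y=\ell.
\label{RBC}
\end{equation}

\medskip\noindent{\bf Definition:} Let $J^m$ be the space of plane divergence-free fields in $W^m_2(D)$.
\begin{itemize}
\item[1)] A function of $(y,t)$ is {\it regular} if, for every $m$, it is infinitely differentiable with values in $J^m$, and each derivative is bounded on bounded time intervals.
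\item[2)] The data $Z_0^\pm$, $U$ are {\it admissible} if they are regular and, when $I=(0,\ell)$, the fields $Z_0^\pm$ vanish near $\cd I$ and $U$ vanishes near $t=0$.
\item[3)] For $\Om=\R^3$, a {\it mild solution} of (\ref{Els}) on $[0,T)$ is a pair $z^\pm$, bounded on $\R^3\times[0,T']$ for all $T'<T$, such that
$$
z^\pm(t)=e^{t(\Delta\pm B\cd_3)}z_0^\pm-\int_0^te^{(t-s)(\Delta\pm B\cd_3)}\,\PP\dv(z^\pm\otimes z^\mp)\,ds.
$$
\item[4)] In a layer, a solution of (\ref{MHD}), (\ref{BC}) is {\it strong} if, for all finite $T$, we have $v,h\in L_\infty(0,T;W^2_2(\Om))$ and $\cd_tv,\cd_th\in L_\infty(0,T;L_2(\Om))$.
\end{itemize}

\noindent Here $\PP$ is the Leray projection and $(\dv(u\otimes b))_i=\cd_j(u_ib_j)$. The kernel of $e^{t\Delta}\PP\dv$ in $\R^n$ satisfies
\begin{equation}
|\mathcal K_t(x)|\le c\,(|x|+\sqrt t)^{-n-1}.
\label{Oseen}
\end{equation}
We write $\|\cdot\|_q$ for the $L_q$ norm in the space variables and $\|z\|_q=\max_\pm\|z^\pm\|_q$. The letter $c$ denotes absolute constants.

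\begin{theorem}\label{Local}
Divergence-free data $z_0^\pm\in L_\infty(\R^3)$ generate a unique mild solution on a maximal interval $[0,T_*)$. It is smooth for $t>0$, and it is unbounded if $T_*<\infty$. There is an absolute $c_0\in(0,\frac1{16}]$ such that $\|z(t)\|_\infty\le2\|z_0\|_\infty$ for $t\le c_0\|z_0\|_\infty^{-2}$. If $\|z\|_\infty\le A$ on $(t_1,t_2)$, then $\nabla z^\pm$ and $(\cd_t\mp B\cd_3)z^\pm$ are bounded on $(t_1+\tau,t_2)$ by a constant depending only on $A$ and $\tau>0$.
\end{theorem}

For the Navier--Stokes equations this is proved in \cite{GIM} and \cite[Section 4]{KNSS}. The factors $e^{\pm tB\cd_3}$ are translations, so they commute with the kernels and preserve the norms involved. The same proofs therefore apply, with constants independent of $B$.

\section{Main Results}

For $w$ defined on $D\times I$ or on $\R^3$, let $\|w\|_*$ be the essential supremum, over the last variable, of the $L_2$ norm of $w$ on the cross-section. Put
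$$
F(M)=(2+M)^{c_*(1+M)},
$$
where $c_*\ge1$ is an absolute constant fixed in Section 3. We prove three theorems.

\begin{theorem}\label{Reduced}
For all admissible data, the reduced system (\ref{RMHD}), supplemented by (\ref{RBC}) when $I=(0,\ell)$, has a unique regular solution defined for all $t\ge0$. If $I=\R$ or $U=0$, and $\|Z_0^\pm\|_*\le M$, then
\begin{equation}
\|Z^\pm(t)\|_*\le M,\qquad\|Z^\pm(t)\|_\infty\le F(M)\,t^{-1/2}\qquad\mbox{for all }t>0.
\label{Rbound}
\end{equation}
\end{theorem}

\begin{theorem}\label{Space}
For every $M>0$ there is $\ep(M)>0$ with the following property. Let $B>0$, and let $v_0$, $h_0$ be divergence-free fields on $\R^3$ with
\begin{equation}
\|v_0\pm h_0\|_*\le M,\qquad\|v_0\pm h_0\|_\infty\le\ep(M)\,B.
\label{Hyp}
\end{equation}
Then the mild solution of the MHD system with data $v_0$, $Be_3+h_0$ exists and is smooth for all $t>0$, and
$$
\|v(t)\pm h(t)\|_\infty\le(2+M)^{c(1+M)}\,t^{-1/2}.
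$$
\end{theorem}

\begin{theorem}\label{Layer}
Let $D=\T^2$ and $I=(0,\ell)$. Take admissible data with $U=0$ for large $t$, and let $Z^\pm$ be the solution from Theorem \ref{Reduced}. There are $B_0$ and $C$ such that the following holds for $B\ge B_0$. In the layer $\Om=\T^2\times(0,\ell B)$, problem (\ref{MHD}), (\ref{BC}) with $z^\pm(x,0)=(Z_0^\pm(x',x_3/B),0)$ has a unique global strong solution. The fields $v$ and $H$ are H\"older continuous on $\overline\Om\times[0,T]$ for every $T$, and
\begin{equation}
\sup_{t\ge0}\big\|z^\pm(x,t)-(Z^\pm(x',x_3/B,t),0)\big\|_{W^1_2(\Om)}\le CB^{-1/2}.
\label{Approx}
\end{equation}
\end{theorem}

Weak solutions of the MHD system were constructed in \cite{LS}. For suitable weak solutions the singular set has zero one-dimensional parabolic measure. This is due to Caffarelli, Kohn and Nirenberg \cite{CKN} for $H=0$, to He and Xin \cite{HX} in the interior, and to Vyalov and Shilkin \cite{VS} at a plane wall; see also \cite{V}, \cite{KK}. One cannot expect this set to be empty in general. Blow-up for $H=0$ has been announced by OpenAI with a smooth force (see \cite{LR}), and by Alp\"oge and Buckmaster without a force (as reported in \cite{GYS}). It is thus natural to ask when the magnetic field itself prevents singularities.

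The known strong-field results \cite{BSS}, \cite{HXY}, \cite{CL}, \cite{WZ} concern waves that are localized along the guide field. Such waves separate before they can distort each other: roughly speaking, $B^{-1}\int\sup_{x'}|\nabla z_0|\,dx_3$ is small. In Theorem \ref{Space} this quantity may be infinite. The number $M$ is a transverse Reynolds number and is arbitrary. No decay or slow variation in $x_3$ is assumed, and (\ref{Hyp}) is invariant under the scaling of the equations. In particular, the theorem covers the critically balanced regime of strong turbulence \cite{GS}.

That regime is governed by (\ref{RMHD}). This system was introduced in \cite{KP}, \cite{Str}, and with (\ref{RBC}) it is the standard model for Parker's coronal heating problem \cite{Par}. Under its scaling $\lambda Z(\lambda x',\lambda^2y,\lambda^2t)$ the total energy is multiplied by $\lambda^{-2}$, compared with $\lambda^{-1}$ for (\ref{MHD}). To our knowledge, its global regularity for large data has not been proved before. Theorem \ref{Reduced} is a counterpart of the theorem of Cao and Titi \cite{CT} on the primitive equations. Theorem \ref{Layer} corresponds to the results of \cite{CG}, \cite{LT} on slowly varying flows.

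The proofs rest on two observations. Along an Alfv\'en characteristic the energy of a cross-section does not increase, and this energy is scale invariant. The resulting critical bound on the drift makes a slightly subcritical norm monotone as well. The use of characteristics goes back to \cite{BSS}, and the small gain of regularity is in the spirit of Meyers \cite{Mey}. Section 6 uses a transversality argument of the kind introduced by Tartar \cite{Tar}, and Section 7 uses the time-derivative estimate of Kiselev and Ladyzhenskaya \cite{KL}.

We do not treat unequal viscosity and resistivity, or no-slip walls parallel to the guide field. In both cases $z^+$ and $z^-$ exchange energy and the first observation fails. The number $\ep(M)$ is obtained by compactness and is not explicit.

\medskip
Section 3 contains the linear estimates in the plane, and Section 4 the proof of Theorem \ref{Reduced}. In Section 5 we estimate the energy in slabs, which is needed for the proof of Theorem \ref{Space} in Section 6. Theorem \ref{Layer} is proved in Section 7.

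\section{Linear Estimates}

In this section all operators act on $D$. We consider the equation
\begin{equation}
\cd_tu-\Delta u+\PP\dv(u\otimes b)=0\qquad\mbox{in }D\times(0,T),\quad T<\infty,
\label{Lin}
\end{equation}
where $b$ and $(u_1,u_2)$ are plane divergence-free fields. We allow $u$ to have a third component, on which $\PP$ acts as the identity. On $\T^2$ the field $u$ has zero mean. We assume that, on each interval $(t_0,T)$ with $t_0>0$, both fields are bounded, $\|u(t)\|_2$ is bounded, and (\ref{Lin}) holds in the Duhamel form. Put $[u]_s=\|(-\Delta)^{s/2}u\|_2$. For $2\le q\le\infty$ we have the usual bounds
\begin{equation}
\|e^{t\Delta}u\|_\infty\le ct^{-\frac12}\|u\|_2,\qquad
\|e^{t\Delta}\PP\dv G\|_\infty\le ct^{-\frac12-\frac1q}\|G\|_q.
\label{Ker}
\end{equation}

\begin{theorem}\label{Meyers}
The norm $\|u(t)\|_2$ does not increase. Moreover, there are absolute constants $c_1\in(0,\frac14]$ and $c_2$ with the following property. Let $\|b(t)\|_2\le M$ for a.e. $t$, and put
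$$
\dl=\frac{c_1}{1+M},\qquad q=\frac2{1-\dl}.
$$
Then $[u(t)]_\dl$ does not increase. If also $\|u(t)\|_2\le M$ on $(0,T)$, then
\begin{equation}
\|u(t)\|_q\le c_2M\,t^{-\dl/2}.
\label{Lq}
\end{equation}
\end{theorem}

\pf{}
\step1 Away from $t=0$ the tensor $u\otimes b$ is square integrable. Hence $u$ lies in the energy class, and
\begin{equation}
\frac d{dt}\|u\|_2^2+2\|\nabla u\|_2^2=0.
\label{En}
\end{equation}
It follows that $(b\cdot\nabla)u$ is square integrable, and then so are $\cd_tu$ and $\nabla^2u$, again away from $t=0$. For $0<\dl\le\frac14$ we may multiply (\ref{Lin}) by $(-\Delta)^\dl u$:
\begin{equation}
\frac12\frac d{dt}[u]_\dl^2+[u]_{1+\dl}^2=-\mathcal I,\qquad
\mathcal I=\int_D(b\cdot\nabla)u\cdot(-\Delta)^\dl u\,dx'.
\label{Hd}
\end{equation}

\step2 We claim that
\begin{equation}
|\mathcal I|\le c\,\dl\,\|b\|_2\,[u]_{1+\dl}^2.
\label{Tri}
\end{equation}
We use the Fourier transform. On $\T^2$ the integrals below are sums over nonzero frequencies. Up to a normalizing constant,
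$$
\mathcal I=\iint i\big(\eta\cdot\hat b(\xi-\eta)\big)\,\hat u(\eta)\cdot\overline{\hat u(\xi)}\,|\xi|^{2\dl}\,d\xi\,d\eta.
$$
Since $\dv b=0$, we have $\eta\cdot\hat b(\xi-\eta)=\xi\cdot\hat b(\xi-\eta)$. The number $\mathcal I$ is real. Taking the conjugate and exchanging $\xi$ and $\eta$, we see that $|\xi|^{2\dl}$ can be replaced by $\frac12(|\xi|^{2\dl}-|\eta|^{2\dl})$. With $f(\xi)=|\xi|^{1+\dl}|\hat u(\xi)|$, this gives
$$
|\mathcal I|\le c\iint\limits_{|\eta|\le|\xi|}|\hat b(\xi-\eta)|\,k(\xi,\eta)\,f(\xi)f(\eta)\,d\xi\,d\eta,
$$
where
$$
k(\xi,\eta)=\frac{r^{-\dl}-r^\dl}{|\xi|},\qquad r=\frac{|\eta|}{|\xi|}.
$$
For $0<r\le1$ we have $r^{-\dl}-r^\dl\le2\dl r^{-\dl}\ln\frac1r\le8\dl r^{-1/2}$. Therefore
$$
\int\limits_{|\eta|\le|\xi|}k^2\,d\eta\le\frac{64\dl^2}{|\xi|}\int\limits_{|\eta|\le|\xi|}\frac{d\eta}{|\eta|}\le c\,\dl^2.
$$
The Cauchy--Schwarz inequality, applied to the factors $|\hat b(\xi-\eta)|f(\eta)$ and $k(\xi,\eta)f(\xi)$, yields (\ref{Tri}).

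\step3 Choose $c_1$ so that $cc_1\le1$, with $c$ from (\ref{Tri}). Then (\ref{Hd}) shows that $[u]_\dl$ does not increase. If $\|u\|_2\le M$, then by (\ref{En}) there is $s\in(0,t)$ with $\|\nabla u(s)\|_2\le Mt^{-1/2}$. Hence
$$
[u(t)]_\dl\le[u(s)]_\dl\le\|u(s)\|_2^{1-\dl}\|\nabla u(s)\|_2^\dl\le Mt^{-\dl/2}.
$$
The constant in the Sobolev inequality $\|u\|_q\le c_2[u]_\dl$ is uniform for $\dl\le\frac14$. Theorem \ref{Meyers} is proved.

\begin{theorem}\label{Sup}
Let $M$, $\dl$, $q$ be as above. Assume that $\|u(t)\|_2\le M$, that $\|b(t)\|_q\le c_2Mt^{-\dl/2}$ for a.e. $t$, and that $A=\sup_t\sqrt t\,\|u(t)\|_\infty$ is finite. Then $A\le F(M)$.
\end{theorem}

\pf{} Let $0<\theta\le\frac12$. Write the Duhamel formula on $((1-\theta)t,t)$ and use (\ref{Ker}), noting that $\frac12+\frac1q=1-\frac\dl2$. We obtain
$$
\|u(t)\|_\infty\le\frac{cM}{\sqrt{\theta t}}+cMA\int_{(1-\theta)t}^t(t-s)^{-1+\frac\dl2}s^{-\frac{1+\dl}2}\,ds.
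$$
So $A\le cM\theta^{-1/2}+c\,\dl^{-1}M\theta^{\dl/2}A$, where we may assume $c\ge1$. Taking $\theta^{\dl/2}=\dl/(2c(1+M))$, we get
$$
A\le2cM\big(2c(1+M)/\dl\big)^{1/\dl}\le F(M),
$$
provided $c_*$ is large enough. Theorem \ref{Sup} is proved.

\section{Global Regularity of the Reduced System}

\pf{ of Theorem \ref{Reduced}}
\step1 A {\it characteristic} is a path $s\mapsto(y(s),\si(s))\in\overline I\times\{+1,-1\}$ with $\dot y=-\si$, whose sign $\si$ is reversed each time $y$ reaches $\cd I$. Let $s_1<s_2<\dots$ be the reflection times, and let $n(s)$ count those up to time $s$. Put
$$
u(s)=(-1)^{n(s)}Z^{\si(s)}(\cdot,y(s),s),\qquad b(s)=Z^{-\si(s)}(\cdot,y(s),s).
$$
Between reflections, (\ref{RMHD}) says that $u$ and $b$ satisfy (\ref{Lin}). By (\ref{RBC}), at time $s_j$ the function $u$ jumps by $g_j=(-1)^j2U(\cdot,y(s_j),s_j)$. With $s_0=0$ and $g_0=u(0)$, the problem becomes
\begin{equation}
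u(t)=\sum_{s_j\le t}e^{(t-s_j)\Delta'}g_j-\int_0^te^{(t-s)\Delta'}\PP\dv'(u\otimes b)\,ds
\label{Char}
\end{equation}
on all characteristics. The pressures in the two equations (\ref{RMHD}) agree automatically, since both solve $-\Delta'P=\cd_i\cd_j(Z_i^+Z_j^-)$.

\step2 For $m\ge2$ we have
\begin{equation}
\|e^{t\Delta'}\PP\dv'(u\otimes b)\|_{W^m_2}\le C_mt^{-1/2}\big(\|u\|_\infty\|b\|_{W^m_2}+\|b\|_\infty\|u\|_{W^m_2}\big).
\label{Tame}
\end{equation}
So, for small $T$, equation (\ref{Char}) is solved by contraction among bounded continuous functions $Z^\pm:\overline I\times[0,T]\to J^2$. This solution is unique and extends to a maximal interval $[0,T_*)$. By (\ref{Tame}) and Gronwall's inequality for the kernel $(t-s)^{-1/2}$, all the norms $\sup_y\|Z^\pm\|_{W^m_2}$ stay bounded on a finite interval as long as $\|Z\|_\infty$ does.

\step3 Suppose $T_*<\infty$. Each characteristic has at most $1+T_*/\ell$ reflections, and none if $I=\R$. Fix a characteristic and regard its drift $b$ as given. Then $u=\sum u_j$, where $u_j=0$ for $t<s_j$, and $u_j$ solves (\ref{Lin}) for $t>s_j$ with $u_j(s_j)=g_j$.

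By Theorem \ref{Meyers}, $\|u_j\|_2\le\|g_j\|_2$. Hence $\|Z^\pm\|_*\le M'$ on $[0,T_*)$, where $M'$ depends only on the data and $T_*$. In particular, every drift satisfies $\|b\|_2\le M'$. With $\dl=c_1/(1+M')$, the same theorem now gives $[u_j]_\dl\le[g_j]_\dl$. Therefore $Z^\pm$, and thus all drifts, are bounded in $L_q(D)$ uniformly in $y$ and $t<T_*$. By (\ref{Ker}),
$$
\|u_j(t)\|_\infty\le\|g_j\|_\infty+C\int_{s_j}^t(t-s)^{-1+\frac\dl2}\|u_j(s)\|_\infty\,ds,
$$
with $C$ independent of the characteristic. This linear inequality bounds $\|Z\|_\infty$ on $[0,T_*)$, which contradicts the maximality of $T_*$. So $T_*=\infty$.

\step4 If $I=\R$ or $U=0$, there are no jumps, and $\|Z^\pm(t)\|_*\le M$. Estimate (\ref{Lq}) then holds on every characteristic. Every drift is a value of $Z^\pm$, so it obeys the same estimate. Theorem \ref{Sup} gives (\ref{Rbound}).

\step5 It remains to prove smoothness in $y$ and $t$. Let $I=\R$. Difference quotients in $y$ satisfy linear equations of the form (\ref{Char}), with $u\otimes b$ differenced by the Leibniz rule. By (\ref{Tame}), Gronwall's inequality and induction on the order, they converge in every $J^m$, uniformly on bounded time intervals. Time derivatives are then given by (\ref{RMHD}).

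Let $I=(0,\ell)$. Extend $Z_0^\pm$ by zero and solve the problem on $\R$. As $\|u\|_2$ does not increase, this solution vanishes near $\cd I$ for small $t$, when also $U=0$. By uniqueness, $Z^\pm$ is regular for small $t$. For later times we repeat the argument with difference quotients in $t$, which respect (\ref{RBC}). Derivatives in $y$ are then given by (\ref{RMHD}). Theorem \ref{Reduced} is proved.

\begin{corollary}\label{Decay}
Under the assumptions of Theorem \ref{Layer}, every derivative of $Z^\pm$ and of the mean-free pressure $P$ is $O(e^{-t/2})$, uniformly in $(x',y)$.
\end{corollary}

\pf{} Step 4, applied from a time after which $U=0$, shows that $\|Z(t)\|_\infty\to0$. On $\T^2$ we have $\|e^{t\Delta'}\|\le e^{-t}$ on $J^m$, and (\ref{Tame}) holds with the extra factor $e^{-3t/4}$. Put $a(t)=e^{t/2}\sup_y\|Z(t)\|_{W^m_2}$. For large $t_1$ and $t>t_1$,
$$
a(t)\le a(t_1)+C_m\sup_{s\ge t_1}\|Z(s)\|_\infty\int_{t_1}^t(t-s)^{-\frac12}e^{-\frac{t-s}4}a(s)\,ds.
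$$
The coefficient of the integral is small, so $a$ is bounded.

The same inequality holds for $\cd_t^jZ$, with the small coefficient $C_m\sup\|Z\|_{W^m_2}$ and an additional term which is bounded by induction on $j$. The equations give the derivatives in $y$ and the pressure. Corollary \ref{Decay} is proved.

\section{Estimates of Energy Functionals}

For a field $w$ on $\R^3$ and $\La>0$ put
$$
N_\La(w)=\sup_{a\in\R}\Big(\frac1\La\int\limits_{|x_3-a|<\La}|w|^2\,dx\Big)^{1/2}.
$$
Clearly $N_\La(w)\le\sqrt2\,\|w\|_*$. Summing over slabs and using the Cauchy--Schwarz inequality, we also get
\begin{equation}
\|e^{\theta\Delta}w\|_\infty\le c\,\theta^{-3/4}\La^{1/2}N_\La(w)\qquad\mbox{for }0<\theta\le\La^2.
\label{Smooth}
\end{equation}

\begin{theorem}\label{Slab}
Let $w$ and $b$ be bounded divergence-free fields on $\R^3\times(t_0,t_1)$ satisfying
\begin{equation}
\cd_tw-\Delta w+\PP\dv(w\otimes b)=0
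\label{Lin3}
\end{equation}
in the Duhamel form. If $t_1-t_0\le\La^2$ and $\int_{t_0}^{t_1}\|b\|_\infty\,dt\le\La$, then
$$
N_\La(w(t))\le c\,N_\La(w(t_0))\qquad\mbox{for }t_0\le t\le t_1.
$$
\end{theorem}

\pf{}
\step1 By scaling we take $\La=1$. Write $N(t)=N_1(w(t))$ and assume $N(t_0)<\infty$. The norm $N_1$ is translation invariant and $\|\mathcal K_t\|_1\le ct^{-1/2}$. So the Picard iterations for the linear equation (\ref{Lin3}) converge both in $L_\infty$ and in this norm. Hence $N(t)$ is bounded.

\step2 Let $G=w\otimes b$, so that $\PP\dv G=\dv G+\nabla P$. For $|x_3|\le2$ we split $\nabla P=\nabla P_1+\Pi$. Here $P_1$ is the double Riesz transform of the restriction of $G$ to $\{|x_3|<3\}$, and
$$
|\Pi(x)|\le c\int\limits_{|\xi_3|\ge3}\frac{|G(\xi)|}{|x-\xi|^4}\,d\xi.
$$
We have $\|P_1\|_2\le c\|b\|_\infty N$. Young's inequality in $x'$ gives, for $|x_3|\le2$,
$$
\|\Pi(\cdot,x_3)\|_{L_2(\R^2)}\le c\int\limits_{|\xi_3|\ge3}\frac{\|G(\cdot,\xi_3)\|_{L_2(\R^2)}}{|x_3-\xi_3|^2}\,d\xi_3\le c\|b\|_\infty N.
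$$

\step3 Take $\phi=\phi(x_3)$ in $C_0^\infty(-2,2)$, equal to 1 on $(-1,1)$. By Step 2, $\phi w$ solves the heat equation with a right-hand side in $L_2(t_0,t_1;W_2^{-1})$. It therefore lies in the energy class, and
$$
\begin{aligned}
\frac d{dt}\int\phi^2|w|^2+2\int\phi^2|\nabla w|^2
={}&\int(\phi^2)''|w|^2+\int(\phi^2)'\big(b_3|w|^2+2P_1w_3\big)\\
&-2\int\phi^2\,\Pi\cdot w\ \le\ c\,(1+\|b\|_\infty)N^2.
\end{aligned}
$$
We integrate in time and take the supremum over translations in $x_3$:
$$
N^2(t)\le cN^2(t_0)+c\int_{t_0}^t(1+\|b\|_\infty)N^2\,ds.
$$
Gronwall's inequality completes the argument. Theorem \ref{Slab} is proved.

\section{The Decay Estimate and\\ the Proof of Theorem \ref{Space}}

By Theorem \ref{Local} it is enough to prove the following statement.

\begin{theorem}\label{Key}
For every $M>0$ there are $K\le(2+M)^{c(1+M)}$ and $\ep>0$ such that, under (\ref{Hyp}), the mild solution satisfies $\sqrt t\,\|z(t)\|_\infty<K$ on $(0,T_*)$.
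\end{theorem}

\pf{}
\step1 The number $K\ge1$ is specified in Step 7 and depends only on $M$. Suppose the assertion fails for a sequence $\ep_n\to0$. Let $T_n$ be the first time at which the $n$-th solution has $\sqrt t\,\|z(t)\|_\infty=K$. If $B$ is its guide field, Theorem \ref{Local} gives $T_n\ge c_0(\ep_nB)^{-2}$.

Replace this solution by $\sqrt{T_n}\,z(\sqrt{T_n}\,x,T_nt)$. The norm $\|\cdot\|_*$ is unchanged, and the guide field becomes $B\sqrt{T_n}$. We obtain mild solutions $z_n^\pm$ on $[0,1]$, with guide fields $B_n\to\infty$, such that
\begin{equation}
\|z_n^\pm(0)\|_*\le M,\qquad\|z_n(t)\|_\infty\le Kt^{-1/2},\qquad\|z_n(1)\|_\infty=K.
\label{Seq}
\end{equation}

\step2 Introduce the moving frames and the stretched variable:
$$
w_n^\pm(x,t)=z_n^\pm(x\mp B_nte_3,t),\qquad W_n^\pm(x',y,t)=w_n^\pm(x',B_ny,t).
$$
Then $w_n^\pm$ solves (\ref{Lin3}) with the drift
\begin{equation}
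b_n^\pm(x,t)=W_n^\mp(x',B_n^{-1}x_3\mp2t,t).
\label{Drift}
\end{equation}
The two signs play the same role. So, after passing to a subsequence and translating, we may assume that
\begin{equation}
|w_n^+(0,1)|\ge K/2.
\label{Big}
\end{equation}

By Theorem \ref{Local}, the $w_n^\pm$ are Lipschitz on $\R^3\times[t_0,1]$ uniformly in $n$, for each $t_0>0$. Hence the $W_n^\pm$ are Lipschitz there in $(x',t)$, uniformly in $n$ and $y$. Along a subsequence,
$$
\begin{gathered}
w_n^+\to w\quad\mbox{locally uniformly in }\R^3\times(0,1],\\
W_n^\pm(t)\to W^\pm(t)\quad\mbox{weakly-$*$ in }L_\infty(\R^3)\mbox{ for every }t\in(0,1].
\end{gathered}
$$
We choose representatives of $W^\pm$ which, for every $y$, satisfy $|W^\pm|\le Kt^{-1/2}$ and the same Lipschitz bounds in $(x',t)$. Since $\dv'W_n^\pm=-B_n^{-1}\cd_yW^\pm_{n,3}$, the horizontal parts of $W^\pm$ are divergence-free in $x'$.

\step3 We claim that, whenever $y_n\to y$ and $t_0>0$,
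\begin{equation}
W_n^\mp(x',y_n\mp2t,t)\to W^\mp(x',y\mp2t,t)\quad\mbox{weakly-$*$ in }L_\infty(\R^2\times(t_0,1)).
\label{Trace}
\end{equation}
Test with a smooth compactly supported function, and split $(t_0,1)$ into intervals of length $\tau$. On each interval, freeze the last argument of $W_n^\mp$ and $W^\mp$ at the left end point $t_j$. This causes an error $O(\tau)$, uniformly in $n$. After the substitution $y'=y_n\mp2t$, each remaining integral pairs $W_n^\mp(t_j)$ with a function of $(x',y')$ that converges in $L_1(\R^3)$. These integrals converge by Step 2. Letting $\tau\to0$ proves (\ref{Trace}).

Next we claim that
\begin{equation}
W_n^\pm(x',y,t)\otimes W_n^\mp(x',y\mp2t,t)\to W^\pm(x',y,t)\otimes W^\mp(x',y\mp2t,t)
\label{Prod}
\end{equation}
weakly-$*$ in $L_\infty(\R^3\times(t_0,1))$. Let $\varphi$ be a test function. For fixed $y$, the functions $\varphi W_n^\pm$ form a precompact set in $L_1(\R^2\times(t_0,1))$. By (\ref{Trace}) and dominated convergence in $y$, we may replace the second factor by its limit. The weak convergence of the first factor then gives (\ref{Prod}).

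\step4 In the variables $(x',y)$, the Duhamel formula for $w_n^\pm$ has the kernels $B_n\mathcal K_t(x',B_ny)$ and the similarly stretched heat kernels. Their convolutions with a test function converge in $L_1(\R^3)$ to convolutions in $x'$ alone. The convergence is dominated by a multiple of $t^{-1/2}$. The limit kernels are the integrals of the original ones over $x_3$, so their symbols are obtained by setting $\xi_3=0$. These are the operators $e^{t\Delta}$ and $e^{t\Delta}\PP\dv$ of Section 3.

By (\ref{Prod}) we can pass to the limit between any two rational positive times, and then extend to all times by continuity. Thus, for a.e. $y$, the pair
\begin{equation}
u(t)=W^\pm(\cdot,y,t),\qquad b(t)=(W_1^\mp,W_2^\mp)(\cdot,y\mp2t,t)
\label{Pair}
\end{equation}
satisfies (\ref{Lin}) on $\R^2\times(0,1)$.

\step5 By (\ref{Seq}), $\int_0^t\|b_n^\pm\|_\infty\,ds\le2K\sqrt t$. Theorem \ref{Slab} yields
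\begin{equation}
N_\La(w_n^\pm(t))\le cM\qquad\mbox{whenever}\quad\La\ge2K\sqrt t,
\label{NL}
\end{equation}
with $c$ independent of $K$. Given an interval $Y\subset\R$, take $\La=B_n|Y|/2$. For large $n$, the mean of $\|W_n^\pm(\cdot,y,t)\|_2^2$ over $y\in Y$ is then at most $(c_3M)^2$, with an absolute $c_3$. Lower semicontinuity, Lebesgue differentiation and Fatou's lemma (to pass from rational $t$ to all $t$) give
$$
\|W^\pm(\cdot,y,t)\|_2\le M_1:=c_3M\qquad\mbox{for a.e. $y$ and all }t\in(0,1].
$$

For fixed $y$, the point $y\mp2t$ avoids any given null set for a.e. $t$. So the drifts in (\ref{Pair}) satisfy $\|b(t)\|_2\le M_1$ for a.e. $t$. By Theorem \ref{Meyers}, $W^\pm(\cdot,y,t)$ obeys (\ref{Lq}), with $M_1$ in place of $M$, for a.e. $y$ and all $t$. The drifts therefore obey it for a.e. $t$, and Theorem \ref{Sup} applies:
\begin{equation}
|W^\pm(x',y,t)|\le F_1t^{-1/2}\quad\mbox{for a.e. $y$ and all }(x',t),\qquad F_1:=F(M_1).
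\label{Gain}
\end{equation}
Note that $F_1$ does not depend on $K$.

\step6 Now we return to the unstretched variables. Apply (\ref{Trace}) to (\ref{Drift}) with $y_n=x_3/B_n$, and use dominated convergence in $x_3$. We find that $b_n^+$ converges weakly-$*$ in $L_\infty(\R^3\times(t_0,1))$ to
$$
b(x,t)=W^-(x',-2t,t).
$$
Hence $w$ solves (\ref{Lin3}) with this drift. By (\ref{Gain}), $\|b(t)\|_\infty\le F_1t^{-1/2}$ for a.e. $t$.

Put $\La=2F_1$ and choose $t_0\le\frac12$ so that $2K\sqrt{t_0}\le\La$. By (\ref{NL}) and Fatou's lemma, $N_\La(w(t_0))\le cM$. Since $\int_0^1\|b\|_\infty\,dt\le\La$, Theorem \ref{Slab} applies to $w$ and gives
$$
N_\La(w(t))\le cM\qquad\mbox{for }t_0\le t\le1.
$$

\step7 Let $0<\theta\le\frac12$. The Duhamel formula on $(1-\theta,1)$, together with (\ref{Smooth}), (\ref{Oseen}) and $\|w(t)\|_\infty\le Kt^{-1/2}$, shows that
$$
|w(0,1)|\le c\,\theta^{-3/4}F_1^{1/2}M+c\,\theta^{1/2}F_1K.
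$$
Take $\theta$ to be a small absolute multiple of $F_1^{-2}$. Then
$$
|w(0,1)|\le c_4F_1^2M+K/4
$$
with an absolute $c_4\ge1$. For $K=8c_4F_1^2(1+M)$ this contradicts (\ref{Big}). This $K$ does not exceed $(2+M)^{c(1+M)}$. Theorems \ref{Key} and \ref{Space} are proved.

\section{Regularity up to the Boundary}

\pf{ of Theorem \ref{Layer}}
\step1 We assume $B\ge1$ and $\ell B\ge1$. Constants $C$ may depend on $\ell$ and the data, but not on $B$ or $t$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product in $L_2(\Om)$.

Let $\mathbf V$ be the space of pairs $\Phi=(\varphi,\psi)$ of divergence-free fields in $W^1_2(\Om)$ with $\varphi=0$ and $\psi_3=0$ on $\cd\Om$. For $u=(v,h)$ and $\tilde u=(\tilde v,\tilde h)$ put
$$
\begin{aligned}
\mathbf l(u,\Phi)&=-B(\cd_3h,\varphi)-B(\cd_3v,\psi),\\
\mathbf b(u,\tilde u,\Phi)&=\big((v\cdot\nabla)\tilde v-(h\cdot\nabla)\tilde h,\varphi\big)+\big((v\cdot\nabla)\tilde h-(h\cdot\nabla)\tilde v,\psi\big).
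\end{aligned}
$$
Then $\mathbf l(\Phi,\Phi)=0$ on $\mathbf V$. The form $\mathbf b$ is antisymmetric in its last two arguments if $v$, $h$ are divergence-free and tangent to $\cd\Om$. The equations take the weak form
\begin{equation}
(\cd_tu,\Phi)+(\nabla u,\nabla\Phi)+\mathbf l(u,\Phi)+\mathbf b(u,u,\Phi)=0\qquad\mbox{for all }\Phi\in\mathbf V.
\label{Weak}
\end{equation}
The natural condition $\cd_3h_1=\cd_3h_2=0$ on the plane walls is the last condition in (\ref{BC}).

\step2 Define $\bar u=(\bar v,\bar h)$ and $\bar P$ by
$$
\bar v\pm\bar h=(Z^\pm(x',x_3/B,t),0),\qquad\bar P=P(x',x_3/B,t).
$$
These fields are divergence-free and horizontal, and $\bar v=(U,0)$ on $\cd\Om$. We look for $u=\bar u+r$ with $r(t)\in\mathbf V$ and $r(0)=0$. By (\ref{RMHD}), identity (\ref{Weak}) becomes
\begin{equation}
(r_t,\Phi)+(\nabla r,\nabla\Phi)+\mathbf l(r,\Phi)+\mathbf b(\bar u+r,r,\Phi)+\mathbf b(r,\bar u,\Phi)=\langle f,\Phi\rangle,
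\label{Rem}
\end{equation}
where $\langle f,\Phi\rangle=-(\cd_3\bar u,\cd_3\Phi)-(\cd_3\bar P,\varphi_3)$.

Each derivative $\cd_3$ of $\bar u$ or $\bar P$ brings a factor $B^{-1}$, while $|\Om|\le CB$. So Corollary \ref{Decay} gives
\begin{equation}
\begin{gathered}
\|\bar u\|_\infty+\|\bar u_t\|_\infty\le Ce^{-t/2},\\
|\langle f,\Phi\rangle|+|\langle f_t,\Phi\rangle|\le CB^{-1/2}e^{-t/2}\big(\|\Phi\|+\|\nabla\Phi\|\big).
\end{gathered}
\label{Err}
\end{equation}
The estimates below are derived for Galerkin approximations of (\ref{Rem}) in any basis of $\mathbf V$. As $\bar u(0)$ vanishes near $\cd\Om$, we can integrate by parts in $\langle f(0),\Phi\rangle$. Taking $\Phi=r_t(0)$, we obtain $\|r_t(0)\|\le CB^{-1/2}$.

\step3 The choice $\Phi=r$, the antisymmetry of $\mathbf b$ and (\ref{Err}) lead to
$$
\frac d{dt}\|r\|^2+\|\nabla r\|^2\le Ce^{-t/2}\big(\|r\|^2+B^{-1}\big).
$$
Consequently,
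\begin{equation}
\sup_t\|r\|^2+\int_0^\infty\|\nabla r\|^2dt\le\frac CB,\qquad\|\nabla r\|^2\le2\|r\|\,\|r_t\|+\frac CB.
\label{First}
\end{equation}

\step4 Differentiate (\ref{Rem}) in time and take $\Phi=r_t$:
$$
\begin{aligned}
\frac12\frac d{dt}\|r_t\|^2+\|\nabla r_t\|^2={}&-\mathbf b(r_t,r,r_t)-\mathbf b(\bar u_t,r,r_t)-\mathbf b(r_t,\bar u,r_t)\\
&-\mathbf b(r,\bar u_t,r_t)+\langle f_t,r_t\rangle.
\end{aligned}
$$
By antisymmetry, the three terms containing $\bar u$ are bounded by
$$
Ce^{-t/2}(\|r\|+\|r_t\|)\|\nabla r_t\|.
$$

For the first term write $r_t=m+\rho$, where $m$ is the mean of $r_t$ over $\T^2$. Both fields in $m$ are horizontal, because the fields in $r_t$ are divergence-free and tangent to $\cd\Om$. Hence $\mathbf b(m,r,m)=0$ by periodicity. The Sobolev constant of $\Om$ is uniform in $B$. Together with Poincar\'e's inequality on $\T^2$, this gives $\|\rho\|_4\le c\|\nabla r_t\|$ and $\|m\|_4\le\|r_t\|_4\le c(\|r_t\|+\|\nabla r_t\|)$. Therefore
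$$
|\mathbf b(r_t,r,r_t)|=|\mathbf b(\rho,r,r_t)+\mathbf b(m,r,\rho)|\le c_5\|\nabla r\|\,\|\nabla r_t\|\big(\|\nabla r_t\|+\|r_t\|\big).
$$

As long as $c_5\|\nabla r\|\le\frac14$, we conclude that
$$
\frac d{dt}\|r_t\|^2\le C\big(e^{-t/2}+\|\nabla r\|^2\big)\|r_t\|^2+CB^{-1}e^{-t/2}.
$$
By (\ref{First}) and Gronwall's inequality, $\|r_t\|^2\le C/B$, and then $\|\nabla r\|^2\le C/B$. For $B\ge B_0$ this gives $c_5\|\nabla r\|\le\frac18$. By continuity, the estimates hold for all $t$.

\step5 Passing to the limit in the Galerkin scheme, we get a global solution of (\ref{Weak}) which satisfies (\ref{Approx}) and has $r_t\in L_\infty(0,\infty;L_2)$.

For a.e. $t$, the field $v$ solves a stationary Stokes problem. The field $h_t-\rot(v\times H)$ is divergence-free and tangent to $\cd\Om$, since $\dv'U=0$. Hence no gradient term appears in the equation for $h$, and its components solve Neumann and Dirichlet problems for the Poisson equation. All right-hand sides are bounded in $L_{3/2}$. Elliptic estimates bound $u$ in $W^2_{3/2}\hookrightarrow W^1_3$. The right-hand sides are then bounded in $L_2$, so $u$ is bounded in $W^2_2$.

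Thus the solution is strong. Interpolating with $u_t\in L_\infty(0,T;L_2)$ shows that it is H\"older continuous on $\overline\Om\times[0,T]$. Uniqueness follows from the energy estimate for the difference of two bounded solutions. Theorem \ref{Layer} is proved.

\end{document}
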